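\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\Ombar}{\overline{\Omega}}
\newcommand{\na}{\nabla}
\newcommand{\io}{\int_\Omega}
\newcommand{\Tmax}{T_{\max}}
\newcommand{\mhat}{\widehat m}
\newcommand{\uhat}{\widehat u}
\newcommand{\vhat}{\widehat v}
\newcommand{\yy}{\langle y\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

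\title{Chemotaxis generically prevents thresholds on population density: optimal growth exponent and blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Neumann problem for
\[
u_t=\eps\Delta u-\na\cdot(u\na v)+\kappa u-\mu u^2,\qquad 0=\Delta v-v+u
\]
in an arbitrary smooth bounded domain of $\R^n$, with $\kappa\ge0$ and $0<\mu<1$. For an open and dense set of continuous initial data, $u$ exceeds every threshold within a fixed time as $\eps\searrow0$. If $\mu>\frac{n-2}n$, the largest density reached from any bounded open set of data is $\eps^{-\gamma+o(1)}$, where $\gamma=\frac{n(1-\mu)}{2-n(1-\mu)}$. If $\mu<\frac{n-2}n$, solutions blow up in finite time, for every $\eps>0$ and in every domain. Hence the global existence condition of Tello and Winkler is optimal.
\end{abstract}

\section{Introduction}

In the model of Keller and Segel \cite{KS70}, cells of density $u$ diffuse and move up the gradient of a signal $v$ that they produce themselves. With logistic growth and a rapidly diffusing signal, the model reads
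\begin{equation}\label{eq:P}
\begin{aligned}
u_t&=\eps\Delta u-\na\cdot(u\na v)+\kappa u-\mu u^2,\\
0&=\Delta v-v+u,\\
\partial_\nu u|_{\partial\Om}&=\partial_\nu v|_{\partial\Om}=0,\qquad u(\cdot,0)=u_0 .
\end{aligned}
\end{equation}
Solutions are global and bounded if $\mu>\frac{n-2}n$ \cite{TW}, and they are still global if $\mu=\frac{n-2}{n}$ and $n\geq 3$ \cite{KaS}.

These bounds need not be uniform in $\eps$. Suppose that $\mu<1$ and
\begin{equation}\label{eq:old}
\|u_0\|_{L^p(\Om)}>C(p)\,\mhat(u_0)\ \text{ for some }p>\frac1{1-\mu},\qquad\text{where }\ \mhat(u_0):=\max\Big\{\frac1{|\Om|}\io u_0,\frac\kappa\mu\Big\}.
\end{equation}
Then $u$ exceeds any given number before a fixed time, once $\eps$ is small. Winkler \cite{W14} proved this for intervals, and Lankeit \cite{La} for radial compatible data in balls. Both deduce it from blow-up in the problem with $\eps=0$. Kang and Stevens \cite{KaS} obtained blow-up for that problem in convex domains without symmetry; see also \cite{Ba}, and \cite{Xu} for indirect signal production. For the fully parabolic system in a ball, Winkler \cite{W17} found a dense set of radial data leading to densities of order $K/\mu$, with $K$ arbitrary. To our knowledge, the known threshold results for \eqref{eq:P} require large data and give no rate in $\eps$.

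For fixed $\eps>0$, blow-up in balls is known for subquadratic degradation \cite{W18,BFL}. For quadratic degradation, Fuest \cite{Fu} proved it when $n\ge5$ and $\mu<\frac{n-4}n$, in a ball and with the J\"ager--Luckhaus signal equation. The closest result to ours is due to Liu, Wang and Zhou \cite{LWZ}. They construct radial blow-up solutions in $\R^3$ for $\kappa=0$, $\mu<\frac13$ and the signal equation $-\Delta v=u$, and they note that their method extends to $\R^n$. They mention nonradial solutions and bounded domains as expected extensions, which they do not carry out.

This leaves three questions about \eqref{eq:P}. Which data lead to large densities? How large do these become? When do they become infinite?

Throughout, $\Om\subset\R^n$, $n\ge1$, is a bounded domain with smooth boundary, $\kappa\ge0$ and $\mu\in(0,1)$. Let $\cC$ be the set of nonnegative functions in $C(\Ombar)$, with the uniform metric. For the solution of \eqref{eq:P}, with maximal existence time $\Tmax$, put
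\[
\cM_\eps(u_0,T):=\sup\big\{u(x,t):\ x\in\Om,\ 0\le t<\min\{T,\Tmax\}\big\}\in[0,\infty].
\]

\begin{theorem}\label{thm:generic}
Let $\cT$ be the set of all $u_0\in\cC$ for which there is $T<\infty$ with $\cM_\eps(u_0,T)\to\infty$ as $\eps\searrow0$.
\begin{enumerate}
\item[(i)] There is $C_*=C_*(\Om,\mu)$ such that $\cT$ contains every $u_0\in\cC$ with $\|u_0\|_{L^\infty(\Om)}>C_*\mhat(u_0)$.
\item[(ii)] $\cT$ contains an open and dense subset of $\cC$.
\end{enumerate}
\end{theorem}

Part (i) contains the main theorem of \cite{La}: take $C(p)=C_*|\Om|^{1/p}$ in \eqref{eq:old}. Part (ii) shows that, generically, no largeness is needed. Some exceptions must remain, since constants do not belong to $\cT$. For $\mu\ge1$ the set $\cT$ would be empty, by comparison with $\|u_0\|_{L^\infty(\Om)}e^{\kappa t}$.

To describe the size of the densities, let
\[
\lambda:=1-\mu,\qquad \gamma:=\frac{n\lambda}{2-n\lambda}\ \text{ if }\mu>\frac{n-2}n,\qquad \gamma:=\infty\ \text{ otherwise}.
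\]

\begin{theorem}\label{thm:rate}
For every nonempty, bounded, open set $\cU\subset\cC$ there is $T_0<\infty$ with the following properties.
\begin{enumerate}
\item[(i)] If $\mu\ge\frac{n-2}n$, then for every $T\in[T_0,\infty]$,
\[
\lim_{\eps\searrow0}\ \frac{\log\sup_{u_0\in\cU}\cM_\eps(u_0,T)}{\log(1/\eps)}=\gamma .
\]
\item[(ii)] If $\mu<\frac{n-2}n$, then for every sufficiently small $\eps$ there is $u_0\in\cU$ with $\Tmax\le T_0$.
\end{enumerate}
Moreover, all $u_0$ in a dense $G_\delta$ subset of $\cC$ satisfy $\limsup_{\eps\searrow0}\frac{\log\cM_\eps(u_0,\infty)}{\log(1/\eps)}=\gamma$.
\end{theorem}

\begin{theorem}\label{thm:blowup}
Let $n\ge3$ and $\eps>0$. Problem \eqref{eq:P} has a solution that blows up in finite time if and only if $\mu<\frac{n-2}n$. In this case, for all $T>0$ and $q\in[1,\frac n2)$, the nonnegative $u_0\in C_c^\infty(\Om)$ for which
\[
\Tmax<T\qquad\text{and}\qquad\lim_{t\nearrow\Tmax}(\Tmax-t)\|u(\cdot,t)\|_{L^\infty(\Om)}=\frac1{1-\mu}
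\]
are dense among the nonnegative functions of $L^q(\Om)$.
\end{theorem}

We do not remove the $o(1)$ in the exponent, and we do not determine the superpolynomial rate at $\mu=\frac{n-2}n$. Nor do we claim that the blow-up is stable.

After collecting elliptic estimates in Section~\ref{sec:ell}, we prove in Section~\ref{sec:par} the upper bound, a pointwise criterion for exceeding thresholds, and an interior estimate that is uniform in the diffusion coefficient. Section~\ref{sec:hyp} treats $\eps=0$. Its main point is that every positive solution comes arbitrarily close to blow-up, when this is measured at the initial time (Lemma~\ref{lem:edge}). A spike of any height can therefore be produced by a uniformly small change of the data (Lemma~\ref{lem:spike}).

In Section~\ref{sec:conc} we show that a suitably adjusted spike collapses self-similarly for as long as diffusion is negligible on its scale. The profiles, and the idea of treating diffusion as a perturbation of them, are due to \cite{LWZ}. We write the profiles explicitly in Lagrangian variables, as is customary for aggregation equations (cf.\ \cite{BLL}). Removing finitely many unstable directions by Brouwer's theorem is also a known strategy \cite{BK,MRRS}. Here it is carried out without symmetry, in the presence of a boundary, and uniformly in $\eps$. The theorems are proved in Section~\ref{sec:proofs}.

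We write $\|\cdot\|_p=\|\cdot\|_{L^p(\Om)}$, $\yy=(1+|y|^2)^{1/2}$ and $B_R=B_R(0)$. We shall mostly use the first equation of \eqref{eq:P} in the form
\begin{equation}\label{eq:nondiv}
u_t+\na v\cdot\na u-\eps\Delta u=u(\kappa-v+\lambda u).
\end{equation}

\section{Preliminaries: Estimates for the signal}\label{sec:ell}

Let $v$ solve $-\Delta v+v=f$ in $\Om$ with $\partial_\nu v=0$. If $f\geq0$, then $0\le v\le\|f\|_\infty$. We use the classical estimates
\begin{equation}\label{eq:ell}
\|v\|_{W^{2,p}(\Om)}\le Cp\|f\|_p\quad(2\le p<\infty),\qquad \|v\|_{C^{m+1,1/2}(\Ombar)}\le C_m\|f\|_{C^m(\Ombar)}\quad(m\ge1);
\end{equation}
see \cite{GT}, and \cite{Yu} for the linear growth in $p$.

\begin{lemma}\label{lem:ell}
We have $\|v\|_{C^1(\Ombar)}\le C\|f\|_{2n}$, and $\|v\|_\infty\le\sigma\|f\|_{4n}+C_\sigma\|f\|_1$ for every $\sigma>0$. If $\|f\|_\infty\le M$, there is $L=L(M,\Om)\ge e\operatorname{diam}\Om$ such that
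\begin{equation}\label{eq:log}
|\na v(x)-\na v(x')|\le L|x-x'|\log\frac L{|x-x'|},\qquad \|D^2v\|_\infty\le L\log\big(e+\|f\|_{C^1(\Ombar)}\big).
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{eq:ell}, Sobolev's embedding and interpolation. For $p\ge2n$, Morrey's inequality gives $|\na v(x)-\na v(x')|\le CpM|x-x'|^{1-n/p}$. Averaging over $\Om\cap B_\rho(x)$ gives $|D^2v(x)|\le C\rho^{1/2}\|f\|_{C^1}+CpM\rho^{-n/p}$ for $\rho\le1$. Take $p=2n+\log_+\frac1{|x-x'|}$ in the first estimate. Take $\rho=(e+\|f\|_{C^1})^{-2}$ and $p=2n+\log\frac1\rho$ in the second.
\end{proof}

In particular, if $f=u(\cdot,t)$ is continuous and bounded, the tangential field $\na v$ generates a flow $\Phi(\cdot,t)$ of homeomorphisms of $\Ombar$ that preserve $\partial\Om$.

\section{The problem with diffusion}\label{sec:par}

\subsection{Existence and upper bounds}

For $u_0\in\cC$ and $\eps>0$, problem \eqref{eq:P} has a unique nonnegative classical solution, and $u$ is unbounded if $\Tmax<\infty$ \cite[Section 3.1]{La}. The underlying contraction argument shows that $\Tmax$ is lower semicontinuous in $u_0$, and that $u$ depends continuously on $u_0$ in $C(\Ombar\times[0,t])$ for $t<\Tmax$. If $u_0\in C^1(\Ombar)\cap C^\infty(\Om)$, then by interior Schauder theory all spatial derivatives of $u$, $u_t$ and $v$ are continuous in $\Om\times[0,\Tmax)$.

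Testing with $u^{q-1}$, $q\ge1$, gives
\begin{equation}\label{eq:Lq}
\frac d{dt}\io u^q+\frac{4(q-1)}q\,\eps\io|\na u^{q/2}|^2\le q\kappa\io u^q+(q\lambda-1)\io u^{q+1}.
\end{equation}
As in \cite[Section 3.2]{La}, H\"older's inequality and an ODE comparison yield
\begin{equation}\label{eq:Lp}
\io u\le|\Om|\,\mhat(u_0),\qquad \io u^p\le\max\Big\{\io u_0^p,\Big(\frac{p\kappa}{1-p\lambda}\Big)^p|\Om|\Big\}\quad\text{for }1\le p<\frac1\lambda .
\end{equation}

\begin{lemma}\label{lem:upper}
If $n\lambda\le2$, all solutions are global. If $n\lambda<2$ and $\gamma'>\gamma$, then $\cM_\eps(u_0,\infty)\le C\eps^{-\gamma'}$ for all $\eps\le1$, where $C$ is uniform for $u_0$ in bounded subsets of $\cC$.
\end{lemma}

\begin{proof}
We run a Moser iteration and track the dependence on $\eps$. Let $T<\Tmax$ and put
\[
M=1+\kappa+\cM_\eps(u_0,T),\qquad \eps'=\min\{\eps,1\},\qquad N_q=\max\Big\{(1+|\Om|)(1+\|u_0\|_\infty),\ \sup_{t\le T}\|u\|_q\Big\}.
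\]
For $q\ge2$ the right side of \eqref{eq:Lq} is at most $qM\io u^q$. Apply Nash's inequality $\|g\|_2^2\le\sigma\|\na g\|_2^2+C\sigma^{-n/2}\|g\|_1^2$ with $g=u^{q/2}$ and $\sigma=\eps'/(qM)\le 1$. This gives
\[
\frac d{dt}\io u^q+qM\io u^q\le CqM\Big(\frac{qM}{\eps'}\Big)^{n/2}N_{q/2}^q,\qquad\text{hence}\qquad N_q\le\Big(C\Big(\frac{qM}{\eps'}\Big)^{n/2}\Big)^{1/q}N_{q/2}.
\]
Let $p\geq1$ with $p>\frac n2$. Iterating along $q=2^ip$, $i\ge1$, we obtain $M\le C(M/\eps')^{n/(2p)}N_p$. Therefore
\begin{equation}\label{eq:moser}
M\le CN_p^{\frac{2p}{2p-n}}(\eps')^{-\frac n{2p-n}} .
\end{equation}
If $n\lambda<2$, then \eqref{eq:Lp} lets us take $p$ arbitrarily close to $\frac1\lambda$, and $\frac n{2p-n}\to\gamma$ as $p\nearrow\frac1\lambda$.

If $n\lambda=2$ (the case of \cite{KaS}), then $n\ge3$, and \eqref{eq:Lq} bounds $\|u\|_{n/2}$ on bounded time intervals. Moreover $\io u^{p+1}\le C\|u\|_{n/2}\|u^{p/2}\|_{W^{1,2}(\Om)}^2$. For $p>\frac n2$ sufficiently close to $\frac n2$, the last term in \eqref{eq:Lq} can thus be absorbed, which bounds $N_p$. Now \eqref{eq:moser} excludes $\Tmax<\infty$.
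\end{proof}

\subsection{A pointwise criterion}

By Lemma~\ref{lem:ell} we can fix $C_*=C_*(\Om,\mu)$ such that
\begin{equation}\label{eq:Cstar}
\|v\|_\infty\le\frac\lambda4\Big(|\Om|^{-\frac1{4n}}\|u\|_{4n}+\frac{C_*}{|\Om|}\|u\|_1\Big).
\end{equation}

\begin{lemma}\label{lem:crit}
Let $u_0\in\cC$, $x_1\in\Om$, $t_1\ge0$ and $M_0>C_*\mhat(u_0)$. Suppose that for all small $\eps$ the solution exists up to time $t_1$ and satisfies $u(x_1,t_1)\ge M_0$. Then $\cM_\eps(u_0,T)\to\infty$ as $\eps\searrow0$, where $T=t_1+\frac8{\lambda M_0}$.
\end{lemma}

\begin{proof}
Otherwise there are $M\ge1$ and $\eps_i\to0$ whose solutions $(u_i,v_i)$ exist and satisfy $u_i\le M$ on $[0,T)$. Let $\Phi_i$ be the flow of $\na v_i$. With $L$ from \eqref{eq:log}, put $\Xi(\rho,t)=L(\rho/L)^{\exp(-Lt)}$. For $0<\rho<L$ we have $\Xi\geq\rho$ and
\[
\Xi_t=L\,\Xi\log\frac L\Xi=L\rho\log\frac L\rho\cdot\Xi_\rho .
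\]
Hence, by \eqref{eq:log},
\begin{equation}\label{eq:flow}
|\Phi_i(x,t)-\Phi_i(x',t)|\le\Xi(|x-x'|,t),\qquad |x-x'|\le\Xi\big(|\Phi_i(x,t)-\Phi_i(x',t)|,t\big).
\end{equation}
Define $\zeta_i(x,t)$ by
\[
\partial_t\zeta_i=\zeta_i\big(\kappa-v_i(\Phi_i(x,t),t)+\lambda\min\{\zeta_i,M+1\}\big),\qquad\zeta_i(x,0)=u_0(x).
\]
These functions are bounded uniformly in $i$. We claim that, for every compact $K\subset\Om$,
\begin{equation}\label{eq:ode}
u_i(\Phi_i(x,t),t)-\zeta_i(x,t)\to0\quad\text{uniformly on }K\times[0,T).
\end{equation}

Fix $x\in K$ and $0<\rho<\dist(K,\partial\Om)$, and write $\xi(t)=\Phi_i(x,t)$. Let $h_0$ be smooth and nondecreasing, with $h_0=0$ on $[0,\frac\rho2]$ and $h_0=1$ on $[\rho,\infty)$. Put $h(x',t)=h_0(\Xi(|x'-\xi(t)|,t))$. Then $h_t+\na v_i\cdot\na h\ge0$ by \eqref{eq:log}, and $|\Delta h|\le C_\rho$. Also $h=1$ where $|x'-\xi|\ge\rho$, and $h=1$ near $\partial\Om$ by \eqref{eq:flow}. Since $\na v_i$ is bounded, the function $w(x',t)=u_i(x',t)-\zeta_i(x,t)$ satisfies
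\[
|w_t+\na v_i\cdot\na w-\eps_i\Delta w|\le C(|w|+\rho+h),\qquad\partial_\nu w=0,\qquad|w(\cdot,0)|\le Mh+\varpi(\rho).
\]
Here $\varpi$ is the modulus of continuity of $u_0$, and $C$ does not depend on $\rho$, $i$ or $x$. The comparison principle gives
\[
|w|\le e^{(2C+M)t}\big(Mh+\varpi(\rho)+\rho+\eps_iC_\rho\big).
\]
As $h(\xi(t),t)=0$, letting $i\to\infty$ and then $\rho\to0$ proves \eqref{eq:ode}.

Now let $K=\{x\in\Om:\dist(x,\partial\Om)\ge\rho\}$ and $N_i(t)=\max_K\zeta_i(\cdot,t)$. By \eqref{eq:flow}, the set $\Om\setminus\Phi_i(K,t)$ lies within distance $\Xi(\rho,T)$ of $\partial\Om$. Fix $\rho$ small and then take $i$ large. By \eqref{eq:ode} we obtain
\[
N_i\le M+1,\qquad N_i(t_1)\ge\frac{M_0}2,\qquad|\Om|^{-\frac1{4n}}\|u_i\|_{4n}\le N_i+M_0-C_*\mhat(u_0).
\]
Thus $v_i\le\frac\lambda4(N_i+M_0)$ by \eqref{eq:Cstar} and \eqref{eq:Lp}. The Lipschitz function $N_i$ therefore satisfies $N_i'\ge\frac\lambda4N_i(3N_i-M_0)$ a.e. The right side is at least $\frac\lambda4N_i^2$ when $N_i\ge M_0/2$. So $N_i(t)\to\infty$ as $t\nearrow T$, a contradiction.
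\end{proof}

\subsection{An interior estimate that is uniform in the diffusion}

The next lemma will be used twice, both times in coordinates in which the transport is expanding. We write $\eta_s=\eta e^{-\delta s}$, where $\eta>0$ and $\delta\in[0,1]$.

\begin{lemma}\label{lem:int}
Let $l\ge1$ and $R,\theta,C_1>0$. There are $\eta_*,C>0$, depending only on these numbers and on $n$, such that the following holds for $\eta\le\eta_*$. Suppose that in $\overline{B_R}\times[0,s_1]$
\begin{equation}\label{eq:S}
\begin{gathered}
\cP w:=w_s+(b+Z)\cdot\na w-D\Delta w=cw+\lambda w^2-Z\cdot\na Q-z(Q+w)+f_1,\\
\na\cdot Z=z-w,\qquad\Delta z=\ell^2(z-w)+f_2 .
\end{gathered}
\end{equation}
Here $Z$ is a gradient field, $D=D(s)$ and $\ell=\ell(s)$ lie in $[0,1]$, and all functions, together with $w_s$, have continuous spatial derivatives of all orders. Assume for all $s$ that
\begin{gather*}
b(0,s)=0,\qquad\zeta\cdot(\na b)\zeta\ge\theta|\zeta|^2\ \ (\zeta\in\R^n),\qquad|c|\le l\theta-2,\qquad\|b\|_{C^l}+\|c\|_{C^l}+\|Q\|_{C^{l+1}}\le C_1,\\
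|w|+|Z|+|z|+\|f_1\|_{C^l}+\|f_2\|_{C^l}\le C_1\eta_s,\qquad\|w(\cdot,0)\|_{C^l}\le C_1\eta .
\end{gather*}
Then $\|w(\cdot,s)\|_{C^l(B_{R/2})}\le C\eta_s$ for all $s\le s_1$.
\end{lemma}

\begin{proof}
We use Bernstein's method. Put
\[
d=\frac{R^2-|y|^2}{2R},\qquad\Gamma=\frac{R^2+|y|^2}{R^2-|y|^2}\ge\max\Big\{1,\frac R{2d}\Big\},\qquad|g|_m=\sum_{i\le m}\sup_{B_R}d^i|\na^ig|,\qquad G=|w|_l .
\]
On a ball $B_{d(y)/2}(y)$, rescaled to unit size, interpolation bounds the $C^{l-1,1/2}$ norm of $w$ by $\sigma G+C_\sigma\eta_s$, for any $\sigma>0$. Apply the interior Schauder estimate there, first to $z$ and then to the potential of $Z$ that vanishes at $y$. This gives, for every $\sigma>0$,
\begin{equation}\label{eq:interp}
|w|_{l-1}+|z|_l+|Z|_l\le\sigma G+C_\sigma\eta_s .
\end{equation}

Let $Y_m=d^{2m}|\na^mw|^2$, and suppose that $G\le1$. We differentiate the first equation of \eqref{eq:S} $m\le l$ times and compute $\cP Y_m$. The contributions are as follows.
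\begin{itemize}
\item Diffusion contributes at most $Dd^{-2}(C_mY_m-Y_{m+1})$, with $C_0=0$, by Young's inequality.
\item The terms in which exactly one derivative falls on $b$ contribute at most $-2m\theta Y_m$.
\item Since $b\cdot\na d\le-\theta|y|^2/R$, the transport of the weight by $b$ contributes at most $-2m\theta(\Gamma-1)Y_m$.
\item The term $c\na^mw$ contributes $2cY_m$.
\item All other terms together are at most $CG\big(|w|_{l-1}+d^{-1}|Z|_lG+|Z|_l+|z|_l+G^2+\eta_s\big)$.
\end{itemize}
Set $Y=\sum_{m\le l}\Lambda^{l-m}Y_m$ with $\Lambda=1+\max_mC_m$. Then the diffusion terms have a nonpositive sum. We also have $l\theta\Gamma-c\ge2\Gamma$, and $Y_m\le G|w|_{l-1}$ for $m<l$. With \eqref{eq:interp} we get
\[
\cP Y\le-4\Gamma Y+C\Gamma G\,(\sigma G+C_\sigma\eta_s+G^2),
\]
where $C$ is independent of $\sigma$. On the parabolic boundary, $Y\le C\eta_s^2$.

Let $G_*=\sup_{s\le s'}e^{\delta s}G(s)$, and assume $G_*\le1$. The maximum principle for $e^{2\delta s}Y$ gives
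\[
G_*^2\le C\eta^2+CG_*(\sigma G_*+C_\sigma\eta+G_*^2).
\]
Fixing $\sigma$ small, we obtain $G_*^2\le C\eta^2+CG_*^3$. Since $G_*$ is continuous in $s'$ and at most $C\eta$ for $s'=0$, it follows that $G_*\le C\eta$ for all $s'\le s_1$, provided $\eta$ is small.
\end{proof}

\section{The problem without diffusion}\label{sec:hyp}

\subsection{Smooth solutions}

We now consider
\begin{equation}\label{eq:H}
u_t+\na v\cdot\na u=u(\kappa-v+\lambda u),\qquad 0=\Delta v-v+u,\qquad\partial_\nu v|_{\partial\Om}=0 .
\end{equation}
No boundary condition is imposed on $u$, and the problem can be solved in both directions of time.

\begin{lemma}\label{lem:smooth}
For every positive $u_0\in C^\infty(\Ombar)$, problem \eqref{eq:H} has a unique smooth positive solution with $u(\cdot,0)=u_0$ on a maximal open interval containing $0$. On a bounded interval containing $0$, the norm $\|u\|_{C^m(\Ombar)}$ is bounded in terms of $\sup u$, $\|u_0\|_{C^m}$ and the length of the interval. In particular, the solution continues as long as it is bounded. Among solutions that are bounded in $C^1$, the dependence on $u_0$ is Lipschitz in the uniform norm.
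\end{lemma}

\begin{proof}
Differentiate the equation and integrate along the flow. By \eqref{eq:ell}, the following hold in integrated form:
\begin{gather*}
\Big|\frac d{dt}\|u\|_{C^1}\Big|\le C(1+\|u\|_\infty+\|D^2v\|_\infty)\|u\|_{C^1},\qquad
\Big|\frac d{dt}\|u\|_{C^m}\Big|\le C_m(1+\|u\|_{C^{m-1}})\|u\|_{C^m}\quad(m\ge2),\\
\Big|\frac d{dt}\|u-\tilde u\|_\infty\Big|\le C(1+\|u\|_{C^1}+\|\tilde u\|_\infty)\|u-\tilde u\|_\infty\quad\text{for two solutions }u,\tilde u.
\end{gather*}
Consider the iteration $u^{i+1}_t+\na v^i\cdot\na u^{i+1}=u^{i+1}(\kappa-v^i+\lambda u^i)$, solved by characteristics. The same computations show that, on a time interval depending only on $\|u_0\|_{C^1}$, it is bounded in every $C^m$ and contracts in $C^0$. This gives existence. The remaining claims follow from the three inequalities, \eqref{eq:log} and Gronwall's lemma, as in \cite{BKM}.
\end{proof}

Along the flow, $1/u$ solves a linear ODE. Put
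\[
\Pi(x,t)=\exp\int_0^t\big(\kappa-v(\Phi(x,\tau),\tau)\big)\,d\tau,\qquad\Sigma(x,t)=1-\lambda u_0(x)\int_0^t\Pi(x,\tau)\,d\tau .
\]
Then
\begin{equation}\label{eq:lagr}
\frac{\Pi(x,t)}{u(\Phi(x,t),t)}=\frac1{u_0(x)}-\lambda\int_0^t\Pi(x,\tau)\,d\tau=\frac{\Sigma(x,t)}{u_0(x)} .
\end{equation}

\subsection{Every solution is on the verge of blow-up}

\begin{lemma}\label{lem:edge}
Let $u_0\in C^\infty(\Ombar)$ be positive, and let $[0,T_+)$ be the forward interval of existence. Then $\inf_{\Om\times[0,T_+)}\Sigma=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:lagr}, $\Sigma>0$. Suppose that $\Sigma\ge\sigma>0$. Then $u\le\sigma^{-1}\|u_0\|_\infty e^{\kappa t}$, so $T_+=\infty$.

Along the flow we have $\lambda u=-\Sigma_t/\Sigma$. Since $\Delta v=v-u$, the product $u\det\na\Phi$ has logarithmic derivative $\kappa-\mu u$. Therefore
\[
\io u(\cdot,t)=e^{\kappa t}\io u_0\,\Sigma(\cdot,t)^{\mu/\lambda}\ge\sigma^{\mu/\lambda}e^{\kappa t}\io u_0 .
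\]
On the other hand, $\frac d{dt}\io u\le\kappa\io u-\frac\mu{|\Om|}(\io u)^2$, so $\limsup_{t\to\infty}\io u\le\kappa|\Om|/\mu$. This is a contradiction both for $\kappa>0$ and for $\kappa=0$.
\end{proof}

From now on, let $p_0=\max\{2n,1/\lambda\}$.

\begin{lemma}\label{lem:spike}
Let $u_0\in C^\infty(\Ombar)$ be positive, let $u$ be the solution of \eqref{eq:H}, and let $\alpha>0$. There are $t_1\in(0,T_+)$, $x_0\in\Om$ and $\rho,C>0$ with the following property. Suppose that $0\le f\in C^\infty(\Ombar)$ satisfies
\[
\|f\|_{p_0}\le\rho\qquad\text{and}\qquad f\le\rho\ \text{ outside }B_\rho(x_0).
\]
Then the solution $\uhat$ of \eqref{eq:H} with $\uhat(\cdot,t_1)=u(\cdot,t_1)+f$ exists on $[0,t_1]$, and
\[
\uhat\le C(1+\|f\|_\infty),\qquad\|\uhat(\cdot,0)-u_0\|_\infty<\alpha .
\]
\end{lemma}

\begin{proof}
Let $\sigma\in(0,1)$. By Lemma~\ref{lem:edge} there are $x_1\in\Om$ and $t_1\in(0,T_+)$ with $\Sigma(x_1,t_1)<\sigma$. Put $x_0=\Phi(x_1,t_1)$. The difference $w=\uhat-u$ solves
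\[
w_t+\na\vhat\cdot\na w=(\kappa-\vhat+\lambda\uhat+\lambda u)w-(\vhat-v)u-\na(\vhat-v)\cdot\na u .
\]
By Lemma~\ref{lem:ell}, $\|\vhat-v\|_{C^1}\le C\|w\|_{p_0}$. As long as $\|w\|_{p_0}\le1$, we therefore have
\[
\frac d{dt}\io|w|^{p_0}\ge(p_0\lambda-1)\io\uhat|w|^{p_0}-C\io|w|^{p_0}\ge-C\io|w|^{p_0},
\]
where $C$ does not depend on $f$. For small $\rho$, this yields $\|w(\cdot,t)\|_{p_0}\le C\rho$ for all $t\le t_1$ with $t\geq0$ at which $\uhat$ exists. Along its flow, $\frac d{dt}\log\uhat\ge-\vhat\ge-C$. This gives the upper bound for $\uhat$, and hence existence on $[0,t_1]$.

Below, $o(1)$ refers to $\rho\to0$ and is uniform in $x$ and $f$. Since $\vhat-v=o(1)$ in $C^1$ and $\na v$ is Lipschitz, we have $\widehat\Phi=\Phi+o(1)$ and $\widehat\Pi=\Pi+o(1)$. Subtracting the identities \eqref{eq:lagr} for $u$ and $\uhat$ gives
\[
\frac1{u_0(x)}-\frac1{\uhat(x,0)}=\Pi(x,t_1)\Big(\frac1{u(\cdot,t_1)}-\frac1{u(\cdot,t_1)+f}\Big)\big(\widehat\Phi(x,t_1)\big)+o(1).
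\]
If $\widehat\Phi(x,t_1)\notin B_\rho(x_0)$, the right side is $o(1)$. Otherwise $x=x_1+o(1)$, and its modulus is at most
\[
\frac{\Pi(x_1,t_1)}{u(x_0,t_1)}+o(1)=\frac{\Sigma(x_1,t_1)}{u_0(x_1)}+o(1)\le\frac\sigma{\min u_0}+o(1).
\]
Choose first $\sigma$ and then $\rho$ small.
\end{proof}

\subsection{Approximation}

\begin{lemma}\label{lem:visc}
Let $\uhat$ range over a family of smooth positive solutions of \eqref{eq:H} on $[0,t_1]$ that is bounded in $C([0,t_1];C^m(\Ombar))$ for every $m$. The following hold uniformly in the family.
\begin{enumerate}
\item[(i)] If $u_0\in\cC$ and $\sigma:=\sqrt\eps+\|u_0-\uhat(\cdot,0)\|_\infty$ is small, then the solution $u$ of \eqref{eq:P} exists on $[0,t_1]$, and $|u-\uhat|\le C\sigma$.
\item[(ii)] If $u_0=\uhat(\cdot,0)$, then $u(\cdot,t_1)\to\uhat(\cdot,t_1)$ in $C^l_{\rm loc}(\Om)$ as $\eps\searrow0$, for every $l$.
\end{enumerate}
\end{lemma}

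\begin{proof}
The differences $w=u-\uhat$ and $z=v-\vhat$ satisfy
\begin{equation}\label{eq:diff}
w_t+\na v\cdot\na w-\eps\Delta w=(\kappa-\vhat+2\lambda\uhat)w+\lambda w^2-\na z\cdot\na\uhat-z(\uhat+w)+\eps\Delta\uhat .
\end{equation}

(i) As long as $|w|\le1$, the right side is bounded by $C(\eps+\|w\|_\infty)$. Moreover $|\partial_\nu w|\le C_1$ on $\partial\Om$. Let $\mathfrak d\in C^\infty(\Ombar)$ be positive in $\Om$ and equal to $\dist(\cdot,\partial\Om)$ near $\partial\Om$. Put $h=\sqrt\eps\,e^{-\mathfrak d/\sqrt\eps}$, so that $\partial_\nu h=1$. Since $\na\vhat$ is tangential and Lipschitz, $|\na\vhat\cdot\na\mathfrak d|\le C\mathfrak d$. Hence
\[
|\na v\cdot\na h|+\eps|\Delta h|\le C(\sqrt\eps+\|w\|_\infty).
\]
By the comparison principle, $|w|\le\|w(\cdot,0)\|_\infty+C_1h+C\int_0^t(\sqrt\eps+\|w\|_\infty)$. Gronwall's lemma completes the proof of (i).

(ii) Let $\xi$ be a trajectory of $\na\vhat$ with $\xi(t_1)$ in a given compact subset of $\Om$. Because $|\na\vhat\cdot\na\mathfrak d|\le C\mathfrak d$, it keeps a uniform distance $2\ell_0\in(0,1]$ from $\partial\Om$. Put $s=t$, $\ell=\ell_0e^{-Lt}$ and $y=(x-\xi)/\ell$. In $B_1$, equation \eqref{eq:diff} takes the form \eqref{eq:S} with
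\begin{gather*}
Q=\uhat,\qquad b=Ly+\frac{\na\vhat(x)-\na\vhat(\xi)}\ell,\qquad Z=\frac{\na_xz}\ell,\qquad D=\frac\eps{\ell^2},\\
c=\kappa-\vhat+2\lambda\uhat,\qquad f_1=\eps\Delta_x\uhat,\qquad f_2=0 .
\end{gather*}
Fix $L$ so large that $\theta=L-\sup|D^2\vhat|$ satisfies $l\theta\ge2+\sup|c|$. By (i), Lemma~\ref{lem:int} applies with $\eta=\sqrt\eps$ and $\delta=0$.
\end{proof}

\section{Self-similar concentration}\label{sec:conc}

In this section we fix $j\in\N$ and put
\[
\theta=\frac1{2j},\qquad\beta=\frac1{n\lambda}+\theta,\qquad k=8j .
\]
We also fix $a>0$ with $4a<\min\{1/\beta,\ n/p_0\}$. In particular $a<\frac18$.

\subsection{The profile}

Let $\sK(y)=-y/(|S^{n-1}||y|^n)$ be the gradient of the Newtonian kernel, and let
\[
\cK g(y)=\int_{\R^n}\big(\sK(y-y')-\sK(-y')\big)g(y')\,dy' .
\]
If $\yy^ag$ is bounded, then $\cK g$ is a gradient field with divergence $-g$. Splitting the integral at $|y'|=2|y|$ gives
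\begin{equation}\label{eq:K}
|\cK g(y)|\le C\yy\,\sup\langle\cdot\rangle^a|g| .
\end{equation}
The same splitting shows that the fields $\cK g$ with $\yy^a|g|\le1$ are locally equicontinuous.

Define the radial function $Q$ by
\[
Q(y)=\frac1{\lambda(1+\rho^{2j})}\quad\text{for }|y|=r(\rho),\qquad\text{where }\ r(\rho)^n=n\int_0^\rho\tau^{n-1}(1+\tau^{2j})^{1/\lambda}\,d\tau .
\]
Put $b=\beta y+\cK Q$ and $c=2\lambda Q-1$.

\begin{lemma}\label{lem:Q}
The function $Q$ is smooth and positive, with $\max Q=Q(0)=1/\lambda$. It satisfies
\[
Q+b\cdot\na Q=\lambda Q^2,\qquad Q\le C\yy^{-1/\beta},\qquad|\na^iQ|\le CQ\yy^{-i}\quad(i=1,2).
\]
The field $b$ is smooth and radial, with $\theta|y|^2\le b\cdot y\le\beta|y|^2$ and $\na b\ge\theta I$.
\end{lemma}

\begin{proof}
We have $r'>0$, and $r(\rho)/\rho$ is a smooth positive function of $\rho^2$. So $Q$ is smooth. As $\rho\to\infty$, $r$ is comparable to $\rho^{2j\beta}$, which gives the decay of $Q$.

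By Newton's theorem, $b=(\beta-F)y$, where $F(r)=r^{-n}\int_0^rQ\tau^{n-1}d\tau$. Since $Q$ decreases, $0\le F\le\frac1{n\lambda}$ and $rF'=Q-nF\le0$. The claims about $b$ follow.

With $h=1+\rho^{2j}$, we have $r^{n-1}r'=\rho^{n-1}h^{1/\lambda}$ and
\[
\frac d{d\rho}(\beta r^n-r^nF)=\rho^{n-1}h^{\frac1\lambda-1}\Big(n\beta h-\frac1\lambda\Big)=\frac d{d\rho}\big(\theta\rho^nh^{1/\lambda}\big).
\]
Hence $(\beta-F)r=\theta\rho r'$, and
\[
b\cdot\na Q=\theta\rho\,\partial_\rho Q=-\frac{\rho^{2j}}{\lambda h^2}=\lambda Q^2-Q .
\]
The bounds on the derivatives follow from $r\partial_rQ=Q(\lambda Q-1)/(\beta-F)$ and the boundedness of $rF'$.
\end{proof}

\subsection{The linearised flow}

We consider
\begin{equation}\label{eq:lin}
w_s+b\cdot\na w-cw=Jw,\qquad\text{where }Jw:=-\na Q\cdot\cK w .
\end{equation}
Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and let $\omega_0=\min\{|y|^k,|y|^{-a}\}$. Let $X_0$ be the space of continuous functions $g$ such that $g/\omega_0\to0$ both at the origin and at infinity. Let $X$ be the Banach space of functions $\chi\pi+g$, where $\pi$ is a polynomial of degree at most $k$ and $g\in X_0$, with norm
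\[
\|\chi\pi+g\|_X=|\pi|+\sup\frac{|g|}{\omega_0}.
\]
Here $|\pi|$ is any fixed norm on these polynomials. The space $C_c^\infty(\R^n)$ is dense in $X$, and $\sup\yy^a|w|\le C\|w\|_X$. For $w\in C^k_c(B_{2R})$ we have $\|w\|_X\le C_R\|w\|_{C^k}$.

\begin{lemma}\label{lem:J}
The set $\{Jg:\ g\text{ measurable},\ |g|\le\omega_0\}$ is relatively compact in $X$. In particular, $J:X\to X$ is compact.
\end{lemma}

\begin{proof}
These functions are locally equicontinuous, and $|Jg|\le C\yy^{-1/\beta}$ by \eqref{eq:K} and Lemma~\ref{lem:Q}.

For $|y|\le1$, subtract from $\sK(y-y')-\sK(-y')$ its Taylor polynomial of degree $k-1$ in $y$. The coefficients of this polynomial are integrable against $\omega_0(y')$. For $|y'|>2|y|$ the remainder is at most $C|y|^k|y'|^{1-n-k}$, and $|y'|^{1-n-k}\omega_0(y')$ is integrable. On $|y'|\le2|y|$, each term contributes $O(|y|^{k+1})$. Thus $\cK g$ is a polynomial with bounded coefficients plus $O(|y|^k)$.

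Since $\na Q(0)=0$, it follows that $Jg=\pi+O(|y|^{k+1})$, with $\deg\pi\le k$ and uniform bounds. As $1/\beta>a$, the Arzel\`a--Ascoli theorem gives the first claim. The second follows because $X_0$ has finite codimension and $J(\chi\pi)$, being smooth and $O(\yy^{-1/\beta})$, lies in $X$.
\end{proof}

\begin{lemma}\label{lem:split}
Equation \eqref{eq:lin} generates a strongly continuous semigroup $S$ on $X$. There are arbitrarily small $\delta\in(0,a\beta]$ with the following property. For some $\varsigma>0$ and some projection $P$ of finite rank that commutes with $S$, the restriction of $S$ to $PX$ extends to a group, and
\begin{equation}\label{eq:dich}
\|S(s)(1-P)\|\le Ce^{-(\delta+\varsigma)s},\qquad\|S(-s)P\|\le Ce^{(\delta-\varsigma)s}\qquad(s\ge0).
\end{equation}
Moreover, there is a subspace $E\subset C_c^\infty(\R^n)$ such that $P:E\to PX$ is bijective.
\end{lemma}

\begin{proof}
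Let $S_0$ be the solution operator of $w_s+b\cdot\na w=cw$. It preserves $X_0$ and $C_c^\infty$. Along a trajectory of $b$, the logarithmic derivative of $|w|/\omega_0$ is at most $1-k\theta=-3$ while $|y|<1$. It is at most $c+a\beta$ while $|y|>1$, and $c+a\beta\le-\frac12$ outside a fixed ball. The time spent between the two balls is bounded, because $b\cdot y\ge\theta|y|^2$. Hence $\|S_0(s)|_{X_0}\|\le Ce^{-s/2}$.

Since $X_0$ has finite codimension and $C_c^\infty$ is dense, $S_0$ is a strongly continuous semigroup on $X$ with essential growth bound at most $-\frac12$. A compact perturbation of the generator does not change the essential growth bound \cite[Proposition IV.2.12]{EN}. So the spectrum of $S(1)$ outside the closed disc of radius $e^{-1/2}$ consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $\delta$ such that the circle of radius $e^{-\delta}$ avoids the spectrum, and let $P$ be the Riesz projection for the part outside this circle. This gives \eqref{eq:dich}. Finally, $P(C_c^\infty)$ is dense in the finite-dimensional space $PX$, and hence equal to it.
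\end{proof}

We fix such a $\delta$ and write $\eta_s=\eta e^{-\delta s}$. We norm $E$ by $\|e\|_E=\sup\yy^{2a}|e|+\|e\|_{C^{k+3}}$.

\subsection{The rescaled problem}

Fix $x_0\in\Om$ and $r_0>0$ with $\overline{B_{4r_0}(x_0)}\subset\Om$. Fix $\phi\in C_c^\infty(B_{3r_0}(x_0))$ with $0\le\phi\le1$ and $\phi=1$ on $B_{2r_0}(x_0)$. The function $\phi$ is always evaluated at $x$, and $Q$ at $y$.

Let $H,\ell_0>0$, and let $(u,v)$ solve \eqref{eq:P} with $u_0\in\cC\cap C^1(\Ombar)\cap C^\infty(\Om)$. Let $\xi'=\na v(\xi,t)$ with $\xi(0)=x_0$. We introduce the variables $s$ and $y$, and new unknowns, by
\begin{gather*}
A=\frac1{H^{-1}-t}=He^s,\qquad\ell=\ell_0e^{-\beta s},\qquad y=\frac{x-\xi}\ell\in\Om_s,\qquad D=\frac\eps{A\ell^2}=\frac\eps{H\ell_0^2}e^{(2\beta-1)s},\\
U=\frac uA,\qquad z=\frac vA,\qquad w=U-\phi Q,\qquad Z=\frac{\na v(x)-\na v(\xi)}{A\ell}-\cK Q .
\end{gather*}
Here $\Om_s$ is the image of $\Om$, and $w$ is extended by zero outside it. In these variables, $A^{-1}(\partial_t+\na v\cdot\na_x-\eps\Delta_x)$ is the operator $\cP$ of \eqref{eq:S}. By \eqref{eq:nondiv} and Lemma~\ref{lem:Q},
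\begin{equation}\label{eq:U}
\cP U=-U+\lambda U^2+\Big(\frac\kappa A-z\Big)U,\qquad\cP Q=-Q+\lambda Q^2+Z\cdot\na Q-D\Delta Q .
\end{equation}

Let $R\ge2$ be so large that all elements of $E$ are supported in $B_R$. Put
\[
\|g\|_*=\sup_{\Om_0}\yy^{2a}|g|+\|g\|_{C^{k+3}(B_{8R})},\qquad N(s)=\sup\yy^a|w(\cdot,s)| .
\]
For some $s_*\in(0,\infty]$ we assume
\begin{equation}\label{eq:small}
H^{-1}+\ell_0^a\le\eta^2,\qquad D(s)\le\eta\eta_s\quad\text{for }0\le s\le s_* .
\end{equation}
Then $A^{-1}+\ell^a+D\le2\eta\eta_s$. We call the solution \emph{trapped} up to $s_1\le s_*$ if $\|w(\cdot,0)\|_*\le\eta$, and if it exists and satisfies $N(s)\le\eta_s$ for $s\le s_1$.

In the rest of this section, constants are independent of $\eps$, $H$, $\ell_0$, $\eta$, $s$ and $s_*$. They are independent of $R$ unless this is indicated. We always take $\eta$ small depending on $R$.

\begin{lemma}\label{lem:far}
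A trapped solution satisfies $|\xi-x_0|\le r_0$ and
\[
0\le z\le C\eta\eta_s,\qquad|Z-\cK w|\le C\eta\eta_s\yy\ \text{ on }\supp\phi,\qquad|w|\le C\eta_s\yy^{-2a}.
\]
\end{lemma}

\begin{proof}
We have $u\le CA\yy^{-a}\le CA\ell^a|x-\xi|^{-a}$. Hence $\|v\|_{C^1}\le C\|u\|_{2n}\le CA\ell^a$. This bounds $z$. It also gives $|d\xi/ds|\le C\ell^a$, so that $|\xi-x_0|\le C\ell_0^a\le r_0$. In particular, $|y|\ge r_0/\ell$ wherever $\phi\ne1$. Note also that $\yy\le C/\ell$ on $\Om_s$.

Let $V$ be the Newtonian potential of $u1_\Om$. Then $\Delta(v-V)=v$ in $\Om$, and $|V|\le C\|u\|_{2n}$ there. Interior estimates give $|D^2(v-V)|\le CA\ell^a$ in $B_{3r_0}(x_0)$. Therefore, on $\supp\phi$,
\[
Z=\cK(U1_{\Om_s}-Q)+O(\ell^a|y|)=\cK w-\cK\big((1-\phi)Q\big)+O(\ell^a|y|).
\]
Since $(1-\phi)Q\le C\ell^a\yy^{-a}$, the second estimate follows from \eqref{eq:K}. It implies $|Z|\le C\eta_s\yy$ on $\supp\phi$.

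For the last estimate we use a barrier. We have $|\cP\phi|+D|\na_y\phi|\le C(\ell^a+D)$. Hence, for $g=Q$ and for $g=\yy^{-2a}$,
\begin{equation}\label{eq:cut}
\cP(\phi g)=\phi\,\cP g+O(\eta\eta_s\,g).
\end{equation}
Moreover $U^2-\phi Q^2=(U+\phi Q)w-\phi(1-\phi)Q^2$, and $(1-\phi)Q\le C\ell^a$. So \eqref{eq:U} yields
\[
|\cP w+(1-c_1)w|\le C\eta_sQ,\qquad\text{where }c_1:=\lambda(U+\phi Q)+\frac\kappa A-z .
\]
There is a fixed $R_0$ such that $c_1\le\frac18$ for $|y|\ge R_0$.

The function $\omega=\phi\yy^{-2a}+\ell^{2a}$ is comparable to $\yy^{-2a}$ on $\Om_s$. Both $\omega$ and $w$ have vanishing normal derivative on $\partial\Om_s$. By \eqref{eq:cut} and $b\cdot y\le\beta|y|^2$, we have $\cP\omega\ge-(2a\beta+C\eta)\omega$. As $2a\beta<\frac12$ and $\delta<\frac14$, it follows that
\[
(\cP+1-c_1)(\eta_s\omega)\ge\tfrac1{16}\eta_s\omega\ge C^{-1}\eta_sQ\qquad\text{for }|y|\ge R_0 .
\]
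We already know that $|w|\le C\eta_s\omega$ for $s=0$ and for $|y|\le R_0$. The comparison principle extends this to all of $\Om_s$, with a larger constant.
\end{proof}

\begin{lemma}\label{lem:err}
Let $\chi_R=\chi(\cdot/R)$. For a trapped solution, $W=\chi_Rw$ satisfies
\begin{equation}\label{eq:duh}
W(s)=S(s)W(0)+\int_0^sS(s-\tau)\cE(\tau)\,d\tau,\qquad\|\cE(s)\|_X\le(CR^{-a}+C_R\eta)\,\eta_s .
\end{equation}
Among solutions trapped up to $s$, the error $\cE(s)\in X$ depends continuously on $u_0\in\cC$.
\end{lemma}

\begin{proof}
On $B_{8R}$ we have $\phi=1$. By \eqref{eq:U}, system \eqref{eq:S} holds there with $c+\kappa/A$ in place of $c$, and with
\[
f_1=D\Delta Q+\frac\kappa AQ,\qquad f_2=-\ell^2Q .
\]
Since $|c+\kappa/A|\le2\le(k+3)\theta-2$, Lemmata~\ref{lem:far} and~\ref{lem:int} give $\|w\|_{C^{k+3}(B_{4R})}\le C_R\eta_s$.

Next, $\Delta z=\ell^2(z-U)$. The gradient fields $Z-\cK w$ and $Z$ have divergence $z$ and $z-w$, respectively. Interior estimates and Lemma~\ref{lem:far} therefore yield
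\[
\|z\|_{C^{k+2}(B_{3R})}+\|Z-\cK w\|_{C^{k+1}(B_{2R})}\le C_R\eta\eta_s,\qquad\|Z\|_{C^{k+1}(B_{2R})}\le C_R\eta_s .
\]
The function $W$ solves $W_s+b\cdot\na W-cW=JW+\cE$, where
\begin{align*}
\cE={}&\chi_R\Big\{D\Delta U-Z\cdot\na w+\lambda w^2+\Big(\frac\kappa A-z\Big)U-(Z-\cK w)\cdot\na Q\Big\}\\
&+w\,b\cdot\na\chi_R+\chi_RJ(w-W)-(1-\chi_R)JW .
\end{align*}
The first line is at most $C_R\eta\eta_s$ in $C^k$, and hence in $X$. Each of the other three terms is at most $CR^{-a}\eta_s$ in $X$:
\begin{itemize}
\item For the first, use $|b\cdot\na\chi_R|\le C$, and $|w|\le CR^{-a}\eta_s\omega_0$ for $|y|\ge R$ (Lemma~\ref{lem:far}).
\item For the second, use the same bound on $w$, Lemma~\ref{lem:J}, and the fact that multiplication by $\chi_R$ has norm at most $1$ on $X$.
\item For the third, use $|JW|\le C\eta_s\yy^{-1/\beta}$ and $1/\beta\ge2a$.
\end{itemize}

The terms containing $\cK w$ cancel in $\cE$. What remains depends continuously on $(s,u_0)$, because $w$, $z$ and $Z$ do so in the uniform norm on $B_{2R}$, and are bounded there with one more derivative than is needed. Finally, integration along the trajectories of $b$ gives Duhamel's formula for $S_0$ with source $JW+\cE$. This is equivalent to the formula in \eqref{eq:duh}.
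\end{proof}

\subsection{Choosing the unstable directions}

\begin{proposition}\label{prop:main}
There are $R$ and $\eta_*>0$ such that the following holds whenever $\eta\le\eta_*$ and \eqref{eq:small} is satisfied. Let $\mathcal B=\{e\in E:\|e\|_E\le\eta/2\}$. Let $u_0^e\in\cC\cap C^1(\Ombar)\cap C^\infty(\Om)$ depend continuously on $e\in\mathcal B$ in the uniform norm, and suppose that
\begin{equation}\label{eq:data}
\big\|H^{-1}u_0^e(x_0+\ell_0\,\cdot)-\phi Q-e\big\|_*\le\eta^2\qquad\text{for all }e\in\mathcal B .
\end{equation}
Then for some $e\in\mathcal B$ the solution of \eqref{eq:P} with initial value $u_0^e$ exists for all finite $s\le s_*$, and
\begin{equation}\label{eq:concl}
\Big|\,(H^{-1}-t)\|u(\cdot,t)\|_\infty-\frac1\lambda\Big|\le\eta_s .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:data}, $\|w(\cdot,0)\|_*\le\eta$ and $\|W(0)-e\|_X\le C_R\eta^2$. By interpolation, $W(0)\in X$ is continuous in $e$. Put $\varrho=R^{-a}+C_R\eta$, with $C_R$ large enough to cover this bound and \eqref{eq:duh}. We can make $\varrho$ as small as we like by choosing first $R$ and then $\eta_*$.

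Let $\vartheta:[0,\infty]\to[0,1]$ be continuous, with $\vartheta=1$ on $[0,\frac12]$ and $\vartheta=0$ on $[1,\infty]$. Put
\[
\Theta(s)=\vartheta\Big(\sup_{\tau\le s}\frac{N(\tau)}{\eta_\tau}\Big),
\]
with $\Theta(s)=0$ if the solution does not exist up to $s$. In that case $N(\tau)>\eta_\tau$ at some earlier time, and this persists for nearby $e$. Thus $\Theta(s)$ is continuous in $e$. Where $\Theta(s)>0$, the solution is trapped up to $s$. Define
\[
\Psi(e)=-(P|_E)^{-1}\Big(P\big(W(0)-e\big)+\int_0^{s_*}\Theta(\tau)S(-\tau)P\cE(\tau)\,d\tau\Big).
\]
By \eqref{eq:dich} and Lemma~\ref{lem:err}, the integrand is continuous in $e$ and bounded by $C\varrho\eta e^{-\varsigma\tau}$. So $\Psi$ is continuous and $\|\Psi(e)\|_E\le C\varrho\eta$. For small $\varrho$, Brouwer's theorem provides a fixed point $e\in\mathcal B$. It satisfies
\[
N(0)+\|W(0)\|_X\le C\varrho\eta,\qquad PW(0)=-\int_0^{s_*}\Theta(\tau)S(-\tau)P\cE(\tau)\,d\tau .
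\]

Suppose that $N\le\eta_\tau/2$ for all $\tau\in[0,s]$, where $s\le s_*$. Then $\Theta=1$ on $[0,s]$, and \eqref{eq:duh} gives
\begin{align*}
PW(s)&=-\int_s^{s_*}\Theta(\tau)S(s-\tau)P\cE(\tau)\,d\tau,\\
(1-P)W(s)&=S(s)(1-P)W(0)+\int_0^sS(s-\tau)(1-P)\cE(\tau)\,d\tau .
\end{align*}
By \eqref{eq:dich}, both have norm at most $C\varrho\eta_s$. Using Lemma~\ref{lem:far} for $|y|\ge R$, we conclude that
\[
N(s)\le C\|W(s)\|_X+CR^{-a}\eta_s\le C\varrho\eta_s\le\frac{\eta_s}4 .
\]
By continuity and the extensibility criterion, the solution exists and satisfies $N(s)\le\eta_s/2$ up to $s_*$. Since $\max\phi Q=1/\lambda$, this proves \eqref{eq:concl}.
\end{proof}

\section{Thresholds, growth rates and blow-up}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Part (i) is Lemma~\ref{lem:crit} with $t_1=0$.

For (ii), let $u_0\in C^\infty(\Ombar)$ be positive and let $\alpha>0$. Such functions are dense in $\cC$. Put $M_0=C_*(\mhat(u_0)+2\alpha)+1$. Apply Lemma~\ref{lem:spike} with a sufficiently narrow bump $f$ such that $f(x_0)=M_0+1$. This gives a solution $\uhat$ of \eqref{eq:H} with $\|\uhat(\cdot,0)-u_0\|_\infty<\alpha$ and $\uhat(x_0,t_1)>M_0+1$.

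Let $\tilde u_0$ lie in a sufficiently small neighbourhood of $\uhat(\cdot,0)$ in $\cC$. Then $M_0>C_*\mhat(\tilde u_0)$. By Lemma~\ref{lem:visc}(i), the solution of \eqref{eq:P} with initial value $\tilde u_0$ is at least $M_0$ at $(x_0,t_1)$ for all small $\eps$. By Lemma~\ref{lem:crit}, the whole neighbourhood lies in $\cT$. So the interior of $\cT$ is dense.
\end{proof}

In the two remaining proofs we use the spikes
\[
f^e(x)=H\phi(x)\,(Q+e)\Big(\frac{x-x_0}{\ell_0}\Big),\qquad e\in\mathcal B .
\]
We fix $\eta\le\eta_*$ so small that $|e|\le Q$ for all $e\in\mathcal B$. By Lemma~\ref{lem:Q},
\begin{equation}\label{eq:fe}
0\le f^e\le CH\ell_0^\sigma|x-x_0|^{-\sigma}\qquad\text{for }0\le\sigma\le1/\beta .
\end{equation}
For $g\in C^\infty(\Ombar)$ and small $\ell_0$, we also have
\begin{equation}\label{eq:bg}
\big\|H^{-1}(g+f^e)(x_0+\ell_0\,\cdot)-\phi Q-e\big\|_*=\big\|H^{-1}g(x_0+\ell_0\,\cdot)\big\|_*\le C_gH^{-1}\ell_0^{-2a}.
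\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Choose a positive $u_0\in C^\infty(\Ombar)$ and $\alpha>0$ such that $\cU$ contains the $\alpha$-ball around $u_0$ in $\cC$. Let $u$, $t_1$, $x_0$ and $\rho$ be as in Lemma~\ref{lem:spike}, and put $T_0=t_1+1$.

If $n\lambda>2$, choose $j$ with $2\beta<1$, and then $\delta\le1-2\beta$. If $n\lambda\le2$, let $j$ be arbitrary and choose $\delta\le1/j$. Fix $R$ and $\eta$ as above, and put $H=\ell_0^{-3a}$.

By \eqref{eq:fe}, $f^e\le C\ell_0^a|x-x_0|^{-4a}$, and $4ap_0<n$. We can therefore fix $\ell_0$ so small that
\begin{itemize}
\item every $f^e$ is admissible in Lemma~\ref{lem:spike};
\item $H^{-1}+\ell_0^a\le\eta^2$;
\item the right side of \eqref{eq:bg} is at most $\eta^2/2$ for $g=u(\cdot,t_1)$.
\end{itemize}
Let $\uhat^e$ solve \eqref{eq:H} on $[0,t_1]$ with $\uhat^e(\cdot,t_1)=u(\cdot,t_1)+f^e$. Then $\uhat^e(\cdot,0)\in\cU$. By Lemmata~\ref{lem:smooth} and~\ref{lem:spike}, this family is bounded in every $C^m$ and continuous in $e$.

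Let $u^e_\eps$ solve \eqref{eq:P} with initial value $\uhat^e(\cdot,0)$. By Lemma~\ref{lem:visc}, for all small $\eps$ these solutions exist up to time $t_1$, and the functions $u^e_\eps(\cdot,t_1)$ satisfy \eqref{eq:data}. They also depend continuously on $e$. We apply Proposition~\ref{prop:main} to them, starting from time $t_1$.

If $n\lambda>2$, then \eqref{eq:small} holds with $s_*=\infty$ as soon as $\eps\le\eta^2H\ell_0^2$. By \eqref{eq:concl}, one of the solutions blows up at time $t_1+H^{-1}\le T_0$. This proves (ii).

If $n\lambda\le2$, then for small $\eps$ condition \eqref{eq:small} holds with $s_*$ defined by $\eps e^{(2\beta-1+\delta)s_*}=\eta^2H\ell_0^2$. By \eqref{eq:concl}, there is $e$ such that
\[
\cM_\eps\big(\uhat^e(\cdot,0),T_0\big)\ge\tfrac12He^{s_*}=c_j\,\eps^{-1/(2\beta-1+\delta)},
\]
where $c_j>0$ does not depend on $\eps$. Now
\[
2\beta-1+\delta\le\frac2{n\lambda}-1+\frac2j=\frac1\gamma+\frac2j .
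\]
Since $j$ is arbitrary and $T_0$ does not depend on it, the lower limit in (i) is at least $\gamma$. For $\gamma<\infty$, Lemma~\ref{lem:upper} shows that the upper limit is at most $\gamma$.

Finally, let $\gamma_i<\gamma$ with $\gamma_i\to\gamma$. The sets
\[
\big\{u_0\in\cC:\ \cM_\eps(u_0,\infty)>\eps^{-\gamma_i}\text{ for some }\eps<1/i\big\}
\]
are open by continuous dependence, and dense by (i) and (ii). By Baire's theorem their intersection is a dense $G_\delta$ set. On it the upper limit is at least $\gamma$, and Lemma~\ref{lem:upper} gives equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
For $\mu\ge\frac{n-2}n$, all solutions are global by Lemma~\ref{lem:upper}. So let $n\lambda>2$. Choose $j$ with $2\beta<1$, then $\delta\le1-2\beta$, and any $x_0\in\Om$.

Let $0\le g\in C_c^\infty(\Om)$, and put $H=\eps\eta^{-2}\ell_0^{-2}$ and $u_0^e=g+f^e\in C_c^\infty(\Om)$. For small $\ell_0$, condition \eqref{eq:small} holds with $s_*=\infty$, and \eqref{eq:data} follows from \eqref{eq:bg}. Proposition~\ref{prop:main} provides $e$ such that $\Tmax=H^{-1}$ and $(\Tmax-t)\|u(\cdot,t)\|_\infty\to1/\lambda$.

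Since $q<\frac n2$, there is $\sigma\in(2,1/\beta]$ with $\sigma q<n$. By \eqref{eq:fe}, $\|u_0^e-g\|_q\le C\ell_0^{\sigma-2}$. Both this quantity and $\Tmax$ tend to zero as $\ell_0\to0$. The functions $g$ are dense among the nonnegative functions of $L^q(\Om)$, so the proof is complete.
\end{proof}

\end{document}
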